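\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\cR{{\mathcal R}}
\def\f{\varphi}
\def\e{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Cluster transformations of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the mutation loops of zero algebraic entropy in every cluster algebra with a reddening sequence. Up to taking a power, such a loop is trivial or acts on coefficient vectors as a Dehn twist acts on laminations, so its degrees are bounded or grow linearly. We deduce that solvable subgroups of these cluster modular groups are virtually abelian. We also prove the conjecture of Galashin and Pylyavskyy on the quadratic growth of $T$-systems of affine $\boxtimes$ affine quivers.
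\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Cluster modular groups were introduced by Fock and Goncharov~\cite{FG} as counterparts of mapping class groups of surfaces. Their elements are {\em mutation loops}, i.e. sequences of mutations taking an exchange matrix $B$ to itself up to a relabeling. A loop $\f$ expresses a new cluster in terms of the initial one, so it is a birational map. Many discrete integrable systems are of this form, and the usual test for integrability is the vanishing of the {\em algebraic entropy} $\lim \frac1j\log\deg\f^j$, see~\cite{BV}.

In this paper, we study the loops passing this test through their action on {\em coefficient vectors}, the rows that can be appended to $B$ and mutated together with it.

For mutation-finite $B$, Felikson and Tumarkin~\cite{FeTu} found all coefficient vectors with a finite orbit under the cluster modular group. Their classification rests on one example, the double arrow. Here the loop $(v_1,v_2)\mapsto(v_2+2\max(v_1,0),-v_1)$ is the Dehn twist of an annulus. It fixes the vector $(1,-1)$, which represents the core curve, and every integer orbit eventually moves by a constant multiple of this vector at each step. The last property makes sense for any exchange matrix.

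\begin{definition}
A mutation loop $\f\ne1$ is a {\em twist} if for every integer coefficient vector $v$ the difference $\f^{j+1}v-\f^jv$ is constant for all sufficiently large $j$.
\end{definition}

By the Nielsen--Thurston classification, a mapping class of zero entropy has a power which is a product of commuting Dehn twists. Our main result is an analogue of this for every matrix with a {\em reddening sequence} (see Section~\ref{principal}). This class contains acyclic quivers, the quivers of Grassmannians and of double Bruhat cells, and most quivers of higher Teichm\"uller theory~\cite{GS,KD}. Almost all of these are mutation-infinite.

\begin{theorem}[Theorem~\ref{t_main}]
\label{i_main}
Let $B$ be a skew-symmetrizable matrix with a reddening sequence, and let $\f$ be a mutation loop. Then exactly one of the following holds:
\begin{itemize}
\item[(1)] $\f$ has finite order;
\item[(2)] some power of $\f$ is a twist; in this case $\deg\f^j$ grows linearly, and this power preserves a non-constant Laurent polynomial;
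\item[(3)] $\f$ has positive entropy.
\end{itemize}
\end{theorem}

For birational maps of the plane, subexponential degree growth is bounded, linear or quadratic~\cite{DF}. For mutation loops in higher rank, the growth has been determined in particular families, such as affine quivers~\cite{KS} and some quivers of period one~\cite{FH}. Ishibashi~\cite{I} proposed a Nielsen--Thurston theory for general loops, and Ishibashi and Kano~\cite{IK1} estimated the entropy under the assumption that the signs of coefficient vectors stabilize along the loop. In Theorem~\ref{i_main} such a stabilization is part of the conclusion. For the loop given by the reddening sequence of a connected acyclic quiver, the three cases are the finite, affine and wild types, see~\cite{IK2}. The theorem extends this trichotomy to all cluster Donaldson--Thomas transformations.

Next, we apply twists to the subgroup structure. The following theorem was proved for mapping class groups in~\cite{BLM,FLM}.

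\begin{theorem}[Theorems~\ref{t_twist},~\ref{t_ab},~\ref{t_solv}]
\label{i_gr}
Let $\Gamma$ be the cluster modular group of a skew-symmetrizable matrix with a reddening sequence. Then
\begin{itemize}
\item[(1)] every abelian subgroup of $\Gamma$ is finitely generated, and it is undistorted in every finitely generated subgroup of $\Gamma$ containing it;
\item[(2)] every solvable subgroup of $\Gamma$ is virtually abelian.
\end{itemize}
\end{theorem}

\begin{cor}[Corollary~\ref{c_lat}]
Let $\Lambda$ be a non-uniform lattice in a connected simple Lie group with finite center and of real rank at least $2$, e.g. $\Lambda=SL_3(\Z)$. Then every homomorphism $\Lambda\to\Gamma$ has finite image.
\end{cor}

Finally, we turn to quivers for which linear growth fails. A bipartite quiver is {\em recurrent} if mutating all vertices of either color reverses all arrows. Mutating the two colors in turn gives the {\em $T$-system}. Galashin and Pylyavskyy~\cite{GP} showed that its entropy can vanish only if the arrows of each of the two directions form a union of finite or affine Dynkin diagrams. They classified the {\em affine $\boxtimes$ affine} quivers, for which all these diagrams are affine, obtaining $40$ infinite families and $13$ exceptional quivers. They conjectured that all these $T$-systems have zero entropy and quadratic growth, and verified this for some of the families. We prove the conjecture without using the classification.

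\begin{theorem}[Theorem~\ref{t_gp}]
\label{i_gp}
Let $T_k(j)$ be the $T$-system of a connected affine $\boxtimes$ affine quiver. Then $\deg T_k(j)$ grows quadratically in $j$, and for any positive initial values $j^{-2}\log T_k(j)$ has a finite positive limit.
\end{theorem}

In particular, Theorem~\ref{i_main} is false without the assumption on $B$. We do not know whether Theorem~\ref{i_gr} needs this assumption, and we do not treat uniform lattices.

All proofs use functions of a coefficient vector that are convex in every seed. For Theorems~\ref{i_main} and~\ref{i_gr} these come from an intersection number, a variant of the $E$-invariant of~\cite{DWZ} and of the $F$-invariant of Cao~\cite{C}. The relation of such invariants to sign-coherence is due to Cao, Fujita and Murakami~\cite{CFM}. The new tool is a twisting number, which replaces the annular projections of Masur and Minsky~\cite{MM} and changes by a bounded amount under each mutation.

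\medskip
\noindent
Section~\ref{background} collects the results we use. Intersection numbers are defined in Section~\ref{inter} and twisting numbers in Section~\ref{twisting}. Theorem~\ref{i_main} is proved in Section~\ref{twists}, and Theorem~\ref{i_gr} in Section~\ref{groups}. Section~\ref{affine} treats affine $\boxtimes$ affine quivers and depends only on Section~\ref{background}.

\section{Background}
\label{background}

We write $[a]_+=\max(a,0)$. The letters $c,C$ denote positive constants which may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

\subsection{Coefficient vectors}

We use the notation of~\cite{FZ4}. Let $B$ be an integer $n\times n$ matrix such that $BD$ is skew-symmetric, where $D=\mathrm{diag}(d_i)$ and the positive integers $d_i$ have no common factor on each connected component of $B$. Mutations assign a matrix $B_t=(b_{ij;t})$ to every vertex $t$ of the $n$-regular tree $\T_n$, with $B_{t_0}=B$.

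A {\em coefficient vector} is a family $v=(v_t)_{t\in\T_n}$ of real row vectors such that
\begin{equation}
\label{mut}
v_{k;t'}=-v_{k;t},\qquad v_{j;t'}=v_{j;t}+[b_{kj;t}]_+v_{k;t}+b_{kj;t}[-v_{k;t}]_+\quad(j\ne k)
\end{equation}
whenever $t$ and $t'$ are joined by an edge labeled $k$. This is the mutation rule for an additional row of $B$ (the vector $\boldsymbol b$ of~\cite{FeTu} is $-v_{t_0}$). On each of the half-spaces $\pm v_{k;t}\ge0$ it is given by a matrix from $GL_n(\Z)$.

Every vertex $t$ provides a {\em chart} $v\mapsto v_t$ identifying coefficient vectors with $\R^n$. Unless another chart is specified, we use the chart $t_0$, with the maximum norm $\|\cdot\|$. A set of coefficient vectors is {\em sign-coherent} if $u_{k;t}v_{k;t}\ge0$ for all its elements $u,v$ and all $k,t$. All changes of charts are linear on the convex cone spanned by such a set.

\subsection{Principal coefficients and reddening sequences}
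\label{principal}

Let $e^\pm_{i;s}$ be the coefficient vector equal in the chart $s$ to plus or minus the $i$-th basis vector, and put $e_i^\pm=e^\pm_{i;t_0}$. The vectors $(e^+_{i;s})_t$ are the rows of a $C$-matrix. By~\cite{GHKK}, the vectors $e^+_{1;s},\dots,e^+_{n;s}$ are sign-coherent, so they form a basis of $\Z^n$ in every chart. The same holds for the $e^-_{i;s}$, since~(\ref{mut}) is invariant under $(B,v)\mapsto(-B,-v)$.

The matrix $B$ has a {\em reddening sequence} if there is a vertex $t^*$ such that
$$\{e_1^+,\dots,e_n^+\}=\{e^-_{1;t^*},\dots,e^-_{n;t^*}\}.$$
In this case $-B_{t^*}$ has one as well.

Denote by $x_{i;t}$ the coefficient-free cluster variables and by $y_{i;t}$ the variables of the $Y$-pattern. The monomials $\hat y_{k;t}=\prod_ix_{i;t}^{b_{ik;t}}$ mutate in the same way as the $y_{k;t}$. Let $g^r_{i;t}$ and $F^r_{i;t}$ be the $g$-vectors and $F$-polynomials with respect to an initial vertex $r$. The $F$-polynomials have non-negative coefficients and constant term $1$ by~\cite{GHKK}, and the separation formulas of~\cite{FZ4} read
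\begin{equation}
\label{sep}
x_{i;t}=x_r^{g^r_{i;t}}F^r_{i;t}(\hat y_r),\qquad
y_{k;t}=\prod_iy_{i;r}^{(e^+_{i;r})_{k;t}}\prod_iF^r_{i;t}(y_r)^{b_{ik;t}}.
\end{equation}
For a subtraction-free rational function $f$ of the $y$-variables, let $\ord_vf$ be its order at $z=0$ after the substitution $y_{i;t_0}=z^{v_{i;t_0}}$. Then $\ord_vy_{k;t}=v_{k;t}$ for all $k,t$.

\subsection{The cluster modular group}

A mutation loop can be described as an automorphism $\gamma$ of $\T_n$ which changes the labels of edges by a permutation $\sigma$ and satisfies $b_{\sigma(i)\sigma(j);\gamma t}=b_{ij;t}$. Its sequence of mutations is the path from $t_0$ to $\gamma^{-1}t_0$. It acts on coefficient vectors by $(\gamma v)_{\sigma(i);\gamma t}=v_{i;t}$, and it defines a birational map with components $x_{\sigma^{-1}(i);\gamma^{-1}t_0}$, whose degree is denoted by $\deg\gamma$.

By the synchronicity theorem~\cite{N}, this birational map is the identity if and only if $\gamma$ fixes $e_1^+,\dots,e_n^+$ (equivalently, $e_1^-,\dots,e_n^-$), and then $\gamma$ fixes all coefficient vectors. The {\em cluster modular group} $\Gamma$ is the group of loops modulo these trivial ones. For $\gamma\in\Gamma$, the notation $\gamma t$ refers to any representative of $\gamma$.

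An element $\gamma\in\Gamma$ acts on $\R^n$ by a piecewise linear homeomorphism. Let $N(\gamma)$ be its Lipschitz constant, and put $\lambda(\gamma)=\lim N(\gamma^j)^{1/j}$.

\subsection{Theta functions}

The following theorem collects the properties of theta functions that we need.

\begin{theorem}[\cite{GHKK}]
\label{theta}
Suppose that some $B_t$ has a reddening sequence. Then for every integer coefficient vector $u$ and every vertex $t$ there is a polynomial $F_u^t$ in $y_{1;t},\dots,y_{n;t}$ with non-negative coefficients and constant term $1$. It is determined by $(B_t,u_t)$, compatibly with relabelings, and has the following properties:
\begin{itemize}
\item[(a)] if $t,t'$ are joined by an edge labeled $k$, then
$$F_u^{t'}=F_u^t\,(1+y_{k;t}^{-1})^{d_k[-u_{k;t}]_+}(1+y_{k;t})^{-d_k[u_{k;t}]_+};$$
\item[(b)] if $w_t=u_t+v_t$, then $F^t_uF^t_v-F^t_w$ has non-negative coefficients;
\item[(c)] if $u=me^-_{i;s}$ with $m>0$, then $F^t_u=(F^t_{i;s})^{md_i}$ and $md_i\,g^t_{i;s}=-u_tD$.
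\end{itemize}
\end{theorem}

Here $F_u^t$ is the $F$-polynomial, in the seed $t$, of the theta function with principal coefficients whose $g$-vector in this seed is $-u_tD$. Property (a) says that a theta function does not depend on the seed, (b) follows from the positivity of the structure constants, and (c) says that cluster monomials are theta functions. The set of $g$-vectors whose theta functions are Laurent polynomials is closed under addition. In the presence of a reddening sequence it contains two opposite orthants, so it is the whole lattice. See~\cite[Theorem~0.3, Propositions~3.6 and~6.4]{GHKK}, and~\cite{Q} for an exposition in terms of $F$-polynomials.

\section{Intersection numbers of coefficient vectors}
\label{inter}

In Sections~\ref{inter}--\ref{groups} we assume that $B$ has a reddening sequence.

The variables $y_{i;t}^{-1}$ form a $Y$-pattern for $-B$. Applying Theorem~\ref{theta} to $-B$ and $-u$, we get polynomials $\bar F_u^t$ in these variables. The factor in (a) is then replaced by its inverse, so
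$$W_u=F_u^t\,\bar F_u^t$$
does not depend on $t$.

\begin{definition}
Let $u,v$ be coefficient vectors, with $u$ integer. Put $h^t(u,v)=-\ord_vF_u^t$ and $\bar h^t(u,v)=-\ord_v\bar F_u^t$. The {\em intersection number} of $u$ and $v$ is
$$I(u,v)=-\ord_vW_u=h^t(u,v)+\bar h^t(u,v).$$
\end{definition}

\begin{example}
For the double arrow and $u=(1,-1)$ we get $W_u=(1+y_1+y_1y_2)^2/(y_1y_2)$, the squared trace function of the core curve of the annulus.
\end{example}

\begin{lemma}
\label{l_I}
The function $I$ is $\Gamma$-invariant and has the following properties.
\begin{itemize}
\item[(I1)] In the chart $t$, each of $h^t(u,\cdot)$, $\bar h^t(u,\cdot)$, $I(u,\cdot)$ is the maximum of a finite set of integer linear forms containing $0$.
\item[(I2)] In the chart $t$, each of $h^t$, $\bar h^t$, $I$ is subadditive in $u$. In particular, $I(u,v)\le C\|u\|\,\|v\|$.
\item[(I3)] For all $k$ and $t$ we have $-u_{k;t}v_{k;t}\le I(u,v)$.
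\end{itemize}
\end{lemma}

\begin{proof}
The invariance and (I1) are immediate from Theorem~\ref{theta}. Subadditivity follows from part (b) of that theorem, and the bound in (I2) follows by writing $u$ as a sum of vectors $e_i^\pm$. By part (a),
$$|h^{t'}(u,v)-h^t(u,v)|=d_k[-u_{k;t}v_{k;t}]_+.$$
Both terms on the left lie between $0$ and $I(u,v)$, which gives (I3).
\end{proof}

Applying $\ord_v$ to the second formula in~(\ref{sep}) with $t=\gamma^{-1}t_0$, we obtain for every vertex $r$
\begin{equation}
\label{act}
(\gamma v)_k=\sum_iv_{i;r}\,(\gamma e^+_{i;r})_k-\sum_i\frac{b_{ik}}{d_i}\,h^r(\gamma^{-1}e_i^-,v).
\end{equation}

\begin{lemma}
\label{l_deg}
Let $E=\{e_1^\pm,\dots,e_n^\pm\}$ and $M(\gamma)=\max_{a\in E}\|\gamma a\|$. Then
$$\deg\gamma\asymp M(\gamma)\asymp N(\gamma)\asymp N(\gamma^{-1})\qquad\text{for }\gamma\in\Gamma.$$
In particular, the entropy of $\gamma$ is $\log\lambda(\gamma)$.
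\end{lemma}

\begin{proof}
By (I3) and (I2),
$$\|\gamma^{-1}v\|\le\sum_{a\in E}I(a,\gamma^{-1}v)=\sum_{a\in E}I(\gamma a,v)\le CM(\gamma)\|v\|,$$
so $M(\gamma^{-1})\asymp M(\gamma)$. By (I2), the exponents occurring in $F_u^{t_0}$ are at most $C\|u\|$. Now~(\ref{act}) with $r=t_0$ gives $N(\gamma)\le CM(\gamma)$, and~(\ref{sep}) together with Theorem~\ref{theta}(c) gives $\deg\gamma\le CM(\gamma)$. Clearly, $M(\gamma)\le N(\gamma)$.

Finally, every $a\in E$ is of the form $e^-_{i;s}$ with $s\in\{t_0,t^*\}$. Composing $x_{i;s}$ with the birational map of $\gamma$, we get a cluster variable of degree at most $C\deg\gamma$. By positivity it contains the monomial $x^g$, where $d_ig=-(\gamma^{-1}a)D$. Hence $M(\gamma^{-1})\le C\deg\gamma$.
\end{proof}

The next notion plays the role of the canonical reduction system of~\cite{BLM}.

\begin{definition}
For a subgroup $H\subset\Gamma$, let $\Fix H$ be the set of coefficient vectors fixed by $H$. The {\em reduction cone} of $H$ is
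$$\cR(H)=\{v\in\Fix H\ :\ I(u,v)=0\text{ for all integer }u\in\Fix H\}.$$
\end{definition}

\begin{prop}
\label{p_red}
If $H$ is finitely generated, then $\cR(H)$ is a sign-coherent convex rational polyhedral cone. The normalizer of $H$ acts on it through a finite group of automorphisms of the lattice of integer points in its span.
\end{prop}

\begin{proof}
The set $\Fix H$ is a finite union of rational polyhedral cones. The integer points of each of them form a finitely generated monoid, so by (I2) only finitely many $u$ are needed in the definition of $\cR(H)$. By (I1), $\cR(H)$ is again a finite union of rational polyhedral cones. Its integer points are sign-coherent by (I3), hence so is the whole of $\cR(H)$.

Therefore the sum of two points of $\cR(H)$ is fixed by $H$, and it lies in $\cR(H)$ by (I1). So $\cR(H)$ is a convex cone contained in an orthant. An element of the normalizer preserves this cone and acts on it by a matrix from $GL_n(\Z)$, so it permutes the primitive vectors of its extremal rays.
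\end{proof}

\section{Twisting numbers and linear growth}
\label{twisting}

\subsection{Twisting numbers}

Let $\delta\ne0$ be an integer coefficient vector, and let $p$ be a coefficient vector with $I(\delta,p)=0$. We call a vertex $t$ {\em good} if $\sgn p_{k;t}=\sgn\delta_{k;t}$ for all $k$, where $\sgn0=0$. If $p=\delta$, then every vertex is good.

\begin{definition}
The {\em twisting number} of $v$ with respect to $(\delta,p)$ at a good vertex $t$ is
$$\tau_t(v)=\sup\{s\ge0\ :\ I(\delta,v-sp)\le I(\delta,v)\},$$
where $v-sp$ is computed in the chart $t$.
\end{definition}

By (I1) and the equality $I(\delta,p)=0$, the function $s\mapsto I(\delta,v-sp)$ is non-decreasing. By (I3), it tends to infinity. So $\tau_t(v)$ is finite, and the function is constant on $[0,\tau_t(v)]$. If $\gamma$ fixes $\delta$ and $p$, then
\begin{equation}
\label{equi}
\tau_{t}(\gamma v)=\tau_{\gamma^{-1}t}(v).
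\end{equation}

\begin{lemma}
\label{l_lip}
Let $t,t'$ be good vertices joined by an edge labeled $k$. If $\delta_{k;t}=0$, then $\tau_{t'}=\tau_t$. Otherwise,
$$|\tau_{t'}(v)-\tau_t(v)|\le\frac{I(\delta,v)}{\delta_{k;t}\,p_{k;t}}.$$
\end{lemma}

\begin{proof}
We omit $t$ from the notation for coordinates. If $\delta_k=0$, then $p_k=0$, and by~(\ref{mut}) the vector $v-sp$ is the same in the two charts.

Let $\delta_k,p_k>0$ (the negative case is symmetric). By (I3) we have $v_k-\tau_t(v)p_k\ge-I(\delta,v)/\delta_k$. Put $s=\tau_t(v)-I(\delta,v)/(\delta_kp_k)$, so that $v_k-sp_k\ge0$. We claim that $\tau_{t'}(v)\ge s$, and we may assume $s\ge0$. Both $v-sp$ and $sp$ lie in the half-space of vectors with non-negative $k$-th coordinate, on which the mutation is linear. Thus $v-sp$ is the same in the two charts, which proves the claim. It remains to exchange $t$ and $t'$.
\end{proof}

\begin{lemma}
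\label{l_low}
Suppose that $t_0$ is good. There is a constant $C$ such that
$$\tau_{t_0}(Sp+p'+w)\ge S-C\|w\|$$
for all $S\ge0$, all $w$, and all $p'$ with $I(\delta,p')=0$.
\end{lemma}

\begin{proof}
Write $I(\delta,\cdot)$ as the maximum of finitely many linear forms $\ell$, one of which is $0$. All of them satisfy $\ell(p)\le0$ and $\ell(p')\le0$. Choose $C$ so that $\ell(sp+w)\le0$ whenever $\ell(p)<0$ and $s\ge C\|w\|$. For such $s$ the value $I(\delta,sp+p'+w)$ is attained by a form with $\ell(p)=0$, so it does not depend on $s$.
\end{proof}

\subsection{Limits of orbits}

\begin{lemma}
\label{l_lim}
Let $\f\in\Gamma$, and let $x$ be an integer coefficient vector. Suppose that $\|\f^{j_m}x\|\to\infty$ and $\f^{j_m}x/\|\f^{j_m}x\|\to p$. Then there are a rational subspace $V\ni p$ and an automorphism $L$ of the lattice $V\cap\Z^n$, of spectral radius at most $\lambda(\f)$, such that $\f^ip=L^ip$ for all $i\in\Z$.
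\end{lemma}

\begin{proof}
By (I3), $-(\f^{j_m+i}x)_{k;t}(\f^{j_m+l}x)_{k;t}\le I(\f^ix,\f^lx)$. Dividing by $\|\f^{j_m}x\|^2$, we see that the orbit of $p$ is sign-coherent. Hence $\f$ acts on the convex cone $K$ spanned by this orbit by a matrix $L\in GL_n(\Z)$. Let $V$ be the smallest rational subspace containing $K$. Since $LK=K$, we have $LV=V$.

For given $j$, the space $\R^n$ is covered by finitely many closed $n$-dimensional cones on which $\f^j$ is given by integer matrices of norm at most $N(\f^j)$. One of these cones contains a relatively open subset of $K$. Its matrix agrees with $L^j$ on $K$, and thus on $V$. So the norm of $L^j$ on $V$ is at most $N(\f^j)$.
\end{proof}

\begin{cor}
\label{c_gap}
There is $\lambda_n>1$ such that $\lambda(\f)>1$ implies $\lambda(\f)\ge\lambda_n$.
\end{cor}

\begin{proof}
Let $1<\kappa<\lambda(\f)$. By Lemma~\ref{l_deg}, the sequence $\kappa^{-j}\|\f^jx\|$, $j\ge0$, is unbounded for some $x\in E$. Take for $j_m$ the indices at which it exceeds all previous terms, and pass to a subsequence to which Lemma~\ref{l_lim} applies. Then $\|L^{-i}p\|\le\kappa^{-i}$ for $i\ge0$, so the spectral radius of $L$ is greater than $1$. Such spectral radii are bounded away from $1$, as only finitely many monic integer polynomials of degree at most $n$ have all roots of modulus at most $2$.
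\end{proof}

\begin{prop}
\label{p_lin}
If $\f$ has zero entropy, then $N(\f^j)\le Cj$ for all $j\ge1$.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{l_deg}, $\|\f^jx\|/j$ is unbounded for some $x\in E$.

\medskip
\noindent
{\bf A periodic limit vector.}
Let $j_m\ge1$ maximize $\|\f^jx\|/\bigl(j(1+1/m)^j\bigr)$. The maximum exists since $\lambda(\f)=1$, and it tends to infinity with $m$. Put $S_m=\|\f^{j_m}x\|$. Then $j_m\to\infty$ and $S_m/j_m\to\infty$. Passing to a subsequence, we may assume that $\f^{j_m}x/S_m\to p$. For every $i\ge0$ we have
$$\|\f^{j_m+i}x\|\le(1+i/j_m)(1+1/m)^iS_m,$$
so $\|\f^ip\|\le1$. Let $L$ be as in Lemma~\ref{l_lim}. By Kronecker's theorem, some power $L^P$ is unipotent. Then $L^{Pi}p$ is a polynomial in $i$ which is bounded for $i\ge0$, so $\f^Pp=p$.

\medskip
\noindent
{\bf An integer vector with the same signs.}
Consider the vectors fixed by $\f^P$ whose coordinates have the same signs as those of $p$ at all vertices of the path from $t_0$ to $\f^{-P}t_0$. They are the solutions of a finite system of homogeneous integer linear equations and strict inequalities. Since $p$ is a solution, there is an integer solution $\delta$. The sequence $I(\delta,\f^jx)$ is periodic, so $I(\delta,p)=0$. Thus twisting numbers with respect to $(\delta,p)$ are defined along this path and along its translates by powers of $\f^P$.

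\medskip
\noindent
{\bf Two estimates of the twisting number.}
Write $j_m=Pq+r$ with $0\le r<P$. By~(\ref{equi}) and Lemma~\ref{l_lip}, applied along $q$ translates of the path,
$$\tau_{t_0}(\f^{j_m}x)=\tau_{\f^{-Pq}t_0}(\f^rx)\le\tau_{t_0}(\f^rx)+Cq\le Cj_m.$$
On the other hand, $\f^{j_m}x=S_mp+o(S_m)$, so Lemma~\ref{l_low} gives $\tau_{t_0}(\f^{j_m}x)\ge S_m-o(S_m)$. This contradicts $S_m/j_m\to\infty$.
\end{proof}

\section{Loops of zero entropy}
\label{twists}

We now improve linear growth to exact arithmetic progressions. With Section~\ref{groups} in mind, we do this for all elements of an abelian group at once.

\begin{lemma}
\label{l_rep}
Let $A\subset\Gamma$ be abelian, and let $e_1,\dots,e_n$ denote either the vectors $e_i^+$ or the vectors $e_i^-$. There are a subgroup $A'\subset A$ of finite index, a sequence $\gamma_m\in A$ and an injective homomorphism $\alpha\mapsto L_\alpha$ from $A'$ to $GL_n(\Z)$ such that for every $\alpha\in A'$
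$$\|L_\alpha\|\le N(\alpha),\qquad \alpha\gamma_me_i=L_\alpha\gamma_me_i\quad\text{for all $i$ and all large $m$}.$$
\end{lemma}

\begin{proof}
{\bf A limit of seeds.}
Let $\Xi$ be the countable set of pairs $\xi=(k,t)$, and write $\xi(v)=v_{k;t}$. For $\gamma\in A$ the vector $c_\xi(\gamma)=(\xi(\gamma e_1),\dots,\xi(\gamma e_n))$ lies in $\Z_{\ge0}^n\setminus0$ or in $\Z_{\le0}^n\setminus0$. Compactify these two discrete sets by points $+\infty$ and $-\infty$ respectively, and let $Y$ be the disjoint union of the results. Every point of $Y$ has a sign, and the sign is continuous.

Let $\Omega\subset Y^\Xi$ be the closure of $\{c(\gamma):\gamma\in A\}$. The group $A$ acts on this compact space by permuting coordinates, with $\alpha c(\gamma)=c(\alpha\gamma)$. Choose $\omega=\lim c(\gamma_m)$ in a minimal non-empty closed invariant subset. Let $\e\in\{\pm\}^\Xi$ be the collection of signs of $\omega$, and let $A'$ be the stabilizer of $\e$.

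For $\xi=(k,t)$, the signs $\e$ select a linear branch of each mutation on the path from $t_0$ to $t$. Composing these branches, we obtain a linear form $\xi^\e$ on $\R^n$. It depends only on the signs at the vertices of the path preceding $t$, and $\xi(\gamma e_i)=\xi^\e(\gamma e_i)$ if $c(\gamma)$ is close to $\omega$.

\medskip
\noindent
{\bf The subgroup $A'$ has finite index.}
Call $\xi$ {\em finite} if $\omega_\xi\ne\pm\infty$. Choose finite $\xi_1,\dots,\xi_r$ such that the forms $\xi_l^\e$ span all forms $\xi^\e$ with finite $\xi$. Let $O\subset\Omega$ consist of the points having the same values as $\omega$ at $\xi_1,\dots,\xi_r$, and the same signs along the paths leading to them. This is a neighborhood of $\omega$. Finitely many of its translates cover the minimal set, so it suffices to show that $\alpha\omega\in O$ implies $\alpha\in A'$.

Let $\alpha\omega\in O$ have signs $\e'$. We prove that $\e'_\xi=\e_\xi$ for $\xi=(k,t)$ by induction on the distance from $t_0$ to $t$. Suppose first that $\xi$ is not finite. Since $\alpha$ commutes with $\gamma_m$, (I3) gives
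$$-\xi(\gamma_me_i)\,\xi(\alpha\gamma_me_j)\le I(e_i,\alpha e_j).$$
As $\max_i|\xi(\gamma_me_i)|\to\infty$, for large $m$ none of the integers $\xi(\alpha\gamma_me_j)$ has the sign opposite to $\e_\xi$. So $\e'_\xi=\e_\xi$.

If $\xi$ is finite, write $\xi^\e=\sum q_l\xi_l^\e$. We have $\xi^{\e'}=\xi^\e$ by induction, and $\xi_l^{\e'}=\xi_l^\e$ by the choice of $O$. Hence
$$(\alpha\omega)_\xi=\sum q_l(\alpha\omega)_{\xi_l}=\sum q_l\,\omega_{\xi_l}=\omega_\xi,$$
which completes the induction.

\medskip
\noindent
{\bf The homomorphism.}
Let $L_\alpha$ be the linear branch of $\alpha$ selected by $\e$. For large $m$ it coincides with $\alpha$ on the $n$-dimensional cone spanned by the $\gamma_me_i$, so $\|L_\alpha\|\le N(\alpha)$. If $\beta\in A'$, then $c(\beta\gamma_m)$ also has limit signs $\e$, so $\alpha\beta\gamma_me_i=L_\alpha L_\beta\gamma_me_i$ for large $m$. Thus $L_{\alpha\beta}=L_\alpha L_\beta$. If $L_\alpha=1$, then $\alpha$ fixes all $\gamma_me_i$, hence all $e_i$, and $\alpha=1$.
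\end{proof}

\begin{theorem}
\label{t_twist}
Every abelian subgroup $A\subset\Gamma$ is finitely generated. It has a subgroup of finite index in which every non-trivial element of zero entropy is a twist.
\end{theorem}

\begin{proof}
Abelian subgroups of $GL_n(\Z)$ are finitely generated~\cite[Chapter~2]{S}, so the first statement follows from Lemma~\ref{l_rep}. Apply that lemma to both the $e_i^+$ and the $e_i^-$. Pass to the subgroup of finite index on which both homomorphisms are defined and are trivial modulo $3$, and let $\f$ be an element of this subgroup of zero entropy.

\medskip
\noindent
{\bf A progression of length three.}
By Proposition~\ref{p_lin}, $\|L_\f^j\|\le Cj$. So the eigenvalues of $L_\f$ are roots of unity, and they are equal to $1$ since $L_\f\equiv1$ modulo $3$. The same bound now gives $(L_\f-1)^2=0$. Let $x\in E$, and take $L_\f$ and $\gamma_m$ for the corresponding choice of sign. For large $m$ the vectors $\gamma_mx$, $\gamma_m\f x$, $\gamma_m\f^2x$ form an arithmetic progression. In other words,
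\begin{equation}
\label{three}
x+\f^2x=2\f x\qquad\text{in the chart }r=\gamma_m^{-1}t_0.
\end{equation}

\medskip
\noindent
{\bf The orbit of $x\in E$.}
For a function $f$ of a coefficient vector put $\Delta f=f(x)-2f(\f x)+f(\f^2x)$. By~(\ref{three}), $\Delta f\ge0$ if $f$ is convex in the chart $r$. The second differences of the sequence $I(e_i^-,\f^jx)$ are the numbers $\Delta I(\f^{-j}e_i^-,\cdot)$. So this is a convex sequence of integers, and it grows at most linearly. Therefore its second differences vanish for large $j$.

Since $I=h^r+\bar h^r$ and both summands are convex, $\Delta h^r(\f^{-j}e_i^-,\cdot)=0$ for large $j$. Formula~(\ref{act}) with $\gamma=\f^j$ now gives $\f^jx-2\f^{j+1}x+\f^{j+2}x=0$. Thus $\f^jx$ is eventually an arithmetic progression. The same argument applies to $\f^{-j}x$.

\medskip
\noindent
{\bf An arbitrary integer vector $v$.}
Use~(\ref{act}) with $r=t_0$ and $\gamma=\f^j$. By the previous step, the first sum is eventually an arithmetic progression, and so is $u_j=\f^{-j}e_i^-$. By Theorem~\ref{theta}(c) and (I2), for large $j$
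$$2h^{t_0}(u_{j+1},v)=h^{t_0}(2u_{j+1},v)\le h^{t_0}(u_j,v)+h^{t_0}(u_{j+2},v).$$
So $h^{t_0}(u_j,v)$ is an eventually convex sequence of integers of at most linear growth, and it is eventually an arithmetic progression. Hence the same is true for $\f^jv$.
\end{proof}

Let $\f$ be a twist and $v$ an integer vector. The eventual difference of the sequence $\f^jv$ is the integer vector $\delta_\f(v)=\lim\f^jv/j$. It is fixed by $\f$. If $u$ is an integer vector fixed by some power of $\f$, then $I(u,\f^jv)$ is bounded, so
\begin{equation}
\label{core}
I(u,\delta_\f(v))=0.
\end{equation}
In particular, $\delta_\f(v)\in\cR(\langle\f\rangle)$. Since $\f\ne1$, at least one of the vectors $\delta_\f(e_i^+)$ is non-zero.

\begin{theorem}
\label{t_main}
Let $\f\in\Gamma$ have infinite order. Then $\f$ has zero entropy if and only if some power $\f^P$ is a twist. In this case $\deg\f^j\asymp j$, and $\f^P$ preserves a non-constant Laurent polynomial in the cluster variables.
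\end{theorem}

\begin{proof}
If the entropy is zero, apply Theorem~\ref{t_twist} to $\langle\f\rangle$. Conversely, let $\f^P$ be a twist, and choose $\delta=\delta_{\f^P}(e_i^+)\ne0$. Then $M(\f^{Pj})\asymp j$, so $\deg\f^j\asymp j$ by Lemma~\ref{l_deg}.

Since $\f^P$ fixes $\delta$, it preserves $W_\delta(\hat y)$. Choose $k$ with $\delta_k\ne0$. The $k$-th column of $B$ is non-zero, because the coordinates at isolated vertices stay bounded along an orbit. So $\delta_kv_k<0$ for some $v$ in the row space of $B$, and $I(\delta,v)>0$ by (I3). Hence $W_\delta$ contains a monomial $y^m$ with $Bm\ne0$. As $\hat y^m=x^{Bm}$ and all coefficients are non-negative, $W_\delta(\hat y)$ is not constant.
\end{proof}

A twist has infinite order, so this proves Theorem~\ref{i_main}.

\section{Abelian and solvable subgroups}
\label{groups}

Let $H$ be a finitely generated group with word length $|\cdot|$. The {\em stable length} $\ell(\alpha)=\lim|\alpha^j|/j$ is invariant under conjugation and satisfies $\ell(\alpha)\le|\alpha|$. On a subgroup $A\cong\Z^k$ it is the restriction of a seminorm on $A\otimes\R$.

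\begin{theorem}
\label{t_ab}
Let $H\subset\Gamma$ be finitely generated, and let $A\cong\Z^k$ be a subgroup of $H$. Then $\ell$ is a norm on $A\otimes\R$. In particular, every abelian subgroup of $H$ is undistorted.
\end{theorem}

\begin{proof}
A seminorm vanishing on a line takes arbitrarily small values at non-zero lattice points. So it suffices to show that $\ell\ge c$ on $A\setminus\{1\}$. By Theorem~\ref{t_twist}, we may assume that all non-trivial elements of $A$ of zero entropy are twists. Together with $1$ they form a subgroup $A_0$, since $N$ is submultiplicative.

\medskip
\noindent
{\bf Elements of positive entropy.}
We have $\log N(\gamma)\le C|\gamma|$ on $H$. By Corollary~\ref{c_gap}, $\ell(\alpha)\ge(\log\lambda_n)/C$ for $\alpha\notin A_0$.

\medskip
\noindent
{\bf Twists.}
Let $m$ be a common multiple of the orders of all finite subgroups of $GL_n(\Z)$, and put $A_1=\{\beta^m:\beta\in A_0\}$. Let $\delta_1,\dots,\delta_r$ be the primitive vectors of the extremal rays of $\cR(A_1)$.

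Take $\alpha\in A_0\setminus\{1\}$ and $x\in E$ such that $\delta=\delta_\alpha(x)\ne0$. The group $A_0$ normalizes $\langle\alpha\rangle$, so $A_1$ fixes $\delta$ by Proposition~\ref{p_red}. By~(\ref{core}), $\delta\in\cR(A_1)$. Write $\delta=\sum s_i\delta_i$ with $s_i\ge0$. Since $\delta$ is a non-zero integer vector, $s_i\ge c$ for some $i$, where $c$ does not depend on $\alpha$.

Consider twisting numbers with respect to $(\delta_i,\delta_i)$. As $\alpha^{mj}x=mj\delta+O(1)$, Lemma~\ref{l_low} gives
$$\tau_{t_0}(\alpha^{mj}x)\ge mjs_i-O(1).$$
The element $\alpha^{mj}$ fixes $\delta_i$ and is represented by at most $C|\alpha^{mj}|$ mutations. By Lemma~\ref{l_lip}, each of them changes the twisting number of $x$ by at most $I(\delta_i,x)$. So~(\ref{equi}) gives
$$\tau_{t_0}(\alpha^{mj}x)\le\tau_{t_0}(x)+C\,I(\delta_i,x)\,|\alpha^{mj}|.$$
There are only finitely many pairs $(\delta_i,x)$. Letting $j\to\infty$, we obtain a positive lower bound for $\ell(\alpha)$ independent of $\alpha$.
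\end{proof}

The passage from stable lengths to solvable groups is standard, cf.~\cite{Co}.

\begin{theorem}
\label{t_solv}
Every solvable subgroup of $\Gamma$ is finitely generated and virtually abelian.
\end{theorem}

\begin{proof}
Let $H\subset\Gamma$ be solvable. Its abelian subgroups are finitely generated, so $H$ is polycyclic by Mal'cev's theorem~\cite[Chapter~2]{S}. We may assume that $H$ is torsion-free. Let $F$ be its Fitting subgroup, which is nilpotent and contains its own centralizer. If $F$ were not abelian, the last non-trivial term of its lower central series would be distorted, contrary to Theorem~\ref{t_ab}. So $F\cong\Z^k$. The action of $H$ on $F$ preserves the norm $\ell$, hence it has finite image. Its kernel is $F$.
\end{proof}

\begin{cor}
\label{c_lat}
Let $\Lambda$ be a non-uniform lattice in a connected simple Lie group with finite center and of real rank at least $2$. Then every homomorphism $\Lambda\to\Gamma$ has finite image.
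\end{cor}

\begin{proof}
If the image is infinite, then the kernel is finite by the normal subgroup theorem~\cite{M}. The group $\Lambda$ is finitely generated and contains a distorted infinite cyclic subgroup~\cite{LMR}. The same then holds for its image, which contradicts Theorem~\ref{t_ab}.
\end{proof}

\section{Quivers of type affine $\boxtimes$ affine}
\label{affine}

In this section we do not assume that $B$ has a reddening sequence.

\subsection{Loops without eigenvectors}

Substitute $x_{i;t_0}=z^{a_i}$ with $a\in\R^n$, and let $a_{i;t}$ be the degree of $x_{i;t}$ in $z$. We call the family $(a_t)$ a {\em tropical cluster}. Since the $\hat y_{k;t}$ form a $Y$-pattern, $v_t=-a_tB_t$ is a coefficient vector. Let $U$ be the set of all coefficient vectors obtained in this way. It is $\Gamma$-invariant, and in the chart $t$ it is the row space of $B_t$.

The mutation~(\ref{mut}) is the composition of a shear
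\begin{equation}
\label{shear}
v\mapsto v+f(v_k)\,(b_{k1},\dots,b_{kn}),\qquad f(s)=[-s]_+,
\end{equation}
and a map from $GL_n(\Z)$. So $\Gamma$ preserves the Lebesgue measure on $U$, normalized in each chart by the lattice of integer points.

An {\em eigenvector} of a loop $\f$ is a vector $v\ne0$ such that $\f v=\mu v$ with $\mu>0$.

\begin{prop}
\label{p_bdd}
Let $B$ be connected. Suppose that there is a non-zero function $h\ge0$ on $U$ which is positively homogeneous and convex in every chart. If $\f\in\Gamma$ has no eigenvectors in $U$, then $\|\f^jv\|\asymp\|v\|$ for $v\in U$ and $j\in\Z$.
\end{prop}

\begin{proof}
Consider all functions $h$ as in the statement whose integral over the unit ball of $U$ is $1$. They form a non-empty convex set. Each $h$ dominates the positive part of a linear form of norm $\max_{\|v\|\le1}h(v)$. So these functions are uniformly bounded on the ball, hence uniformly Lipschitz, and the set is compact. By Schauder's fixed point theorem we may choose $h$ such that $h\circ\f=\mu h$ with $\mu>0$.

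The zero set $Z$ of $h$ is a closed $\f$-invariant cone, convex in every chart. If in some chart it is not a linear subspace, then its set of rays is homeomorphic to a closed ball, and Brouwer's theorem gives an eigenvector. So $Z$ is a linear subspace in every chart.

Suppose that $v\in Z$ and $v_k\ne0$. Let $v'\in Z$ be the vector opposite to $v$ in the chart obtained from $t_0$ by mutation at $k$. By~(\ref{mut}), $v+v'=-|v_k|(b_{k1},\dots,b_{kn})$, so $Z$ contains the $k$-th row of $B$. This row has a non-zero entry at every neighbor of $k$. By connectedness, $Z$ contains all rows, which is impossible since $h\ne0$.

Thus $Z=0$ and $h(v)\asymp\|v\|$. The map $\f$ takes $\{h\le1\}$ onto $\{h\le\mu\}$ and preserves the measure, so $\mu=1$.
\end{proof}

\subsection{Quadratic growth}

Let $Q$ be a connected bipartite quiver. Let $M_1$ be the symmetric adjacency matrix of the graph formed by the arrows from white to black vertices, and $M_2$ that of the remaining arrows. The quiver is recurrent if and only if $M_1M_2=M_2M_1$, see~\cite{GP}. Its $T$-system is
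\begin{equation}
\label{T}
T_k(j+1)\,T_k(j-1)=\prod_iT_i(j)^{(M_1)_{ki}}+\prod_iT_i(j)^{(M_2)_{ki}}.
\end{equation}
Here $T_k(j)$ is defined for even $j$ if $k$ is white and for odd $j$ if $k$ is black, and the variables with $j=0,1$ form the initial cluster. The shift $j\mapsto j+2$ is a mutation loop $\f$.

Suppose that $Q$ is affine $\boxtimes$ affine, so that the eigenvalues of $M_1$ and $M_2$ lie in $[-2,2]$ and include $2$. The Perron vector $\nu$ of $M_1+M_2$ is a positive eigenvector of both matrices, hence
$$M_1\nu=M_2\nu=2\nu.$$
We normalize $\nu$ to have Euclidean length $1$ and include it in an orthonormal basis of common eigenvectors. Up to sign, $\nu$ is the only basis vector with eigenvalues $(2,2)$. The only one with eigenvalues $(-2,-2)$ is obtained from $\nu$ by changing the signs at the black vertices.

\begin{theorem}
\label{t_gp}
For every $k$ we have $\deg T_k(j)\asymp j^2$ as $j\to\infty$. For any positive initial values, $j^{-2}\log T_k(j)$ has a finite positive limit.
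\end{theorem}

\begin{proof}
{\bf The tropical system.}
For a tropical cluster $a$, let $a_k(j)$ be the degree of $T_k(j)$ in $z$. We put $a_k(j)=0$ if $T_k(j)$ is not defined. Then
$$a(j+1)+a(j-1)=\max\bigl(M_1a(j),M_2a(j)\bigr).$$
Put $w(j)=(M_1-M_2)a(j)$ and $w^\pm(j)=[\pm w(j)]_+$. We have
\begin{equation}
\label{w}
\begin{aligned}
w^-(j)&=a(j+1)+a(j-1)-M_1a(j),\\
w^+(j)&=a(j+1)+a(j-1)-M_2a(j).
\end{aligned}
\end{equation}
The vectors $w(j)$ and $w(j+1)$ are supported on different colors. The coefficient vector of $a$ is $v=w(1)-w(0)$, and $\f^jv=w(2j+1)-w(2j)$. By~(\ref{w}), the functions $m_j(a)=\langle\nu,a(j)\rangle$ satisfy
\begin{equation}
\label{m}
m_{j+1}-2m_j+m_{j-1}=\langle\nu,w^+(j)\rangle=\langle\nu,w^-(j)\rangle=\frac12\sum_k\nu_k|w_k(j)|.
\end{equation}

\medskip
\noindent
{\bf A convex function on $U$.}
Every $T_k(j)$ is a Laurent polynomial with positive coefficients in every cluster. So $m_j$ is a convex positively homogeneous function of $a_t$ for each $t$. Let $D_j$ be its maximum on the unit ball in the chart $t_0$. Take an integer $a$ with $v\ne0$. All $\f^jv$ are non-zero integer vectors, so~(\ref{m}) gives $D_j\ge cj^2$ for large $j$.

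The functions $m_j/D_j$ are $1$-Lipschitz, so a subsequence converges to a non-zero function $h$, convex in every chart. By~(\ref{m}), $m_j\ge m_0+j(m_1-m_0)$, with equality if $v=0$. Hence $h\ge0$, and $h$ vanishes on the subspace $\{a_tB_t=0\}$ in each chart. Being sublinear, $h$ is invariant under translations by this subspace. So it descends to a function on $U$ as in Proposition~\ref{p_bdd}.

\medskip
\noindent
{\bf There are no eigenvectors in $U$.}
Suppose that $\f v=\rho^2v$ with $\rho>0$, so that $w(j+2)=\rho^2w(j)$ for all $j$. Since $M_1$ and $M_2$ commute, (\ref{w}) implies
$$w^-(j+1)+w^-(j-1)-M_2w^-(j)=w^+(j+1)+w^+(j-1)-M_1w^+(j).$$
Put $P^\pm=w^\pm(0)+\rho^{-1}w^\pm(1)$ and $\kappa=\rho+\rho^{-1}\ge2$. Combining the equations for $j=0$ and $j=1$, we get
$$(\kappa-M_2)P^-=(\kappa-M_1)P^+.$$
Let $\eta\ne\nu$ be a vector of our basis, with eigenvalues $(\alpha,\beta)$. Then $(\kappa-\beta)\langle\eta,P^-\rangle=(\kappa-\alpha)\langle\eta,P^+\rangle$. The two factors are non-negative and not both zero, so $\langle\eta,P^+\rangle\langle\eta,P^-\rangle\ge0$. By~(\ref{m}), $\langle\nu,P^+\rangle=\langle\nu,P^-\rangle$. As $P^+$ and $P^-$ have disjoint supports,
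$$0=\langle P^+,P^-\rangle\ge\langle\nu,P^\pm\rangle^2.$$
Since $P^\pm\ge0$, we conclude that $P^+=P^-=0$, and thus $v=0$.

\medskip
\noindent
{\bf Growth of degrees.}
By Proposition~\ref{p_bdd}, $\|\f^jv\|\asymp\|v\|$. So the vectors $w(j)$ are bounded, and~(\ref{m}) gives
\begin{equation}
\label{quad}
c\|v\|j^2-O(j)\le m_j(a)\le C\|v\|j^2+O(j).
\end{equation}
Consider the component of $a(j)$ along a basis vector with eigenvalues $(\alpha,\beta)$. If $\alpha\ne\beta$, it is bounded together with $w(j)$. If $\alpha=\beta$ and $|\alpha|<2$, then by~(\ref{w}) it satisfies $s_{j+1}-\alpha s_j+s_{j-1}=O(1)$, so it is $O(j)$. The two remaining components are $\pm m_j$. Therefore, whenever $T_k(j)$ is defined,
\begin{equation}
\label{asym}
a_k(j)=2\nu_k\langle\nu,a(j)\rangle+O(j).
\end{equation}
As a function of $a$, $a_k(j)$ is the support function of the Newton polytope of $T_k(j)$. So~(\ref{quad}) and~(\ref{asym}) prove the first statement.

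\medskip
\noindent
{\bf One positive solution.}
Let $b_k(j)$ be the value of $\log T_k(j)$ at $x_i=e^{a_i}$, extended by zero as before. Consider the map $\Psi(b)=\frac12\log(e^{M_1b}+e^{M_2b})$, with all operations taken coordinatewise. It is monotone and satisfies $\Psi(b+s\nu)=\Psi(b)+s\nu$. Moreover, $\Psi_k(b)\to\infty$ as $b_i\to\infty$ for every neighbor $i$ of $k$. Since $Q$ is connected, the Perron--Frobenius theorem for such maps~\cite[Theorem~2]{GG} gives $b$ and $s$ with $\Psi(b)=b+s\nu$. Then $b_k(j)=b_k+s\nu_kj^2$ defines a solution of~(\ref{T}).

\medskip
\noindent
{\bf All positive solutions.}
Put $G_j(a)=\langle\nu,b(j)\rangle/j^2$. The gradient of $b_k(j)$ lies in the Newton polytope of $T_k(j)$, so the functions $G_j$ are uniformly Lipschitz. By the previous step they are bounded at one point, so $G=\limsup G_j$ is finite and continuous. Adding to $a$ a vector $a'$ with $a'B=0$ changes $j^2G_j$ by $m_j(a')=O(j)$. Thus $G$ is a function of $v=-aB\in U$. Since $b(j)\ge a(j)$, (\ref{quad}) gives $G\ge c\|v\|$.

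The shift $j\mapsto j+2$ of positive solutions induces a homeomorphism of $U$ preserving $G$. It also preserves the Lebesgue measure, because its mutations are obtained by taking $f(s)=\log(1+e^{-s})$ in~(\ref{shear}). The sets $\{G\le R\}$ are compact and invariant. In particular, the vectors $\omega(j)=(M_1-M_2)b(j)$ are bounded. Then $b(j+1)+b(j-1)-M_1b(j)$ is bounded too, and~(\ref{asym}) holds with $b$ in place of $a$.

The second difference of $\langle\nu,b(j)\rangle$ is
$$\sum_k\nu_k\log\bigl(2\cosh(\omega_k(j)/2)\bigr),$$
where $k$ runs over the vertices of one color. It is bounded below by a positive constant. By Birkhoff's ergodic theorem on the sets $\{G\le R\}$, its averages over $j$ converge for almost all $a$. For these $a$ the sequence $G_j(a)$ converges. By equicontinuity it converges for all $a$, and the limit is positive. Now~(\ref{asym}) for $b$ proves the second statement.
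\end{proof}

\begin{remark}
Comparing Theorems~\ref{t_main} and~\ref{t_gp}, we see that no affine $\boxtimes$ affine quiver has a reddening sequence. The two kinds of growth come from opposite behavior of coefficient vectors. A twist moves them to infinity along its reduction cone, while under the loop of Theorem~\ref{t_gp} every integer vector of $U$ has a finite orbit.
\end{remark}

\end{document}
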